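\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\Ha}{\mathcal{H}^{d-1}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\p}{\partial}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\ex}{\mathfrak{e}}
\newcommand{\nS}{\nabla_{\Sigma}}
\newcommand{\ta}{\mathrm{t}}
\newcommand{\wto}{\overset{*}{\rightharpoonup}}
\allowdisplaybreaks

\begin{document}

\title[Weak solutions of surface diffusion]
{Global weak solutions and weak-strong uniqueness for surface diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
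We construct global-in-time weak solutions of the surface diffusion flow, in every dimension and from every set of finite perimeter. We also show that any weak solution agrees with the classical one for as long as the latter exists, and we prove a corresponding stability estimate. At almost every time, the interface of the solutions we construct is $C^2$-rectifiable and its mean curvature has a square integrable approximate gradient. In the plane, this gradient is exactly the mass flux, so the equation holds in the sense of distributions, with no hypothesis on the convergence of energies. In higher dimensions an additional flux may be carried by surface area that is lost in the approximation; this area can be made arbitrarily small. The proofs rest on a weak formulation in terms of skew-symmetric matrix fields, an explicit time discretization for the Moreau--Yosida envelope of the perimeter, and a compactness theorem for interfaces with bounded curvature gradient.
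\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
An interface that conserves the volume it encloses can reduce its area by diffusion through the bulk or by diffusion along the interface itself. The first mechanism gives the Mullins--Sekerka equation. The second gives the surface diffusion flow, which Mullins~\cite{Mullins} introduced to describe thermal grooving. Both are gradient flows of the area for a metric of $H^{-1}$ type~\cite{CahnTaylor}, both are of higher order, and neither has a comparison principle. Under surface diffusion, smooth embedded interfaces can run into themselves in finite time (\cite{GigaIto} and~\cite{MayerSimonett}). A description of the evolving phase for all times therefore requires weak solutions.

One asks two things of a weak solution concept. Solutions should exist globally for general data, and they should coincide with the classical solution while there is one. For the Mullins--Sekerka equation both are known. Weak solutions were constructed by Luckhaus and Sturzenhecker~\cite{LS} under an assumption on the convergence of energies, and without it by Chen~\cite{Chen}, R\"oger~\cite{Roeger}, and Hensel and Stinson~\cite{HS}. Fischer, Hensel, Laux and Simon~\cite{FHLS} proved weak-strong uniqueness for the solutions of~\cite{HS} in dimensions two and three. Their work is our starting point.

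Much less is known for surface diffusion. Classical solutions exist for short times (\cite{ElliottGarcke} and~\cite{EMS}), and for all times near spheres and other stable sets (\cite{EMS} and~\cite{AFJM}). The minimizing movements scheme proposed by Cahn and Taylor~\cite{CahnTaylor} has been shown to converge to the classical solution for regular data in three dimensions~\cite{CFJK}. We are not aware of a construction that continues a general interface through changes of topology, even in the plane. The obstacle is that the metric is the $H^{-1}$ metric \emph{of the current interface}. It degenerates when the interface does, and it changes under any finite displacement. Moreover, the dissipation controls the gradient of the curvature but not the curvature itself.

In this paper we prove both global existence and weak-strong uniqueness for surface diffusion, in every dimension.

\subsection{Weak solutions and weak-strong uniqueness for interface evolution}
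In the absence of a comparison principle, the main tool for uniqueness is the relative entropy method. It was developed for interface problems by Fischer and Hensel~\cite{FischerHensel} and by Fischer, Hensel, Laux and Simon~\cite{FHLS20}, and we use the error functional of those works and of~\cite{FHLS}. The method is compatible with solution concepts based on oriented varifolds. See Jerrard and Smets~\cite{JerrardSmets} for the binormal curvature flow, where the weak formulation also involves curls of test fields, and Hensel and Laux~\cite{HenselLaux} for mean curvature flow. For volume-preserving flows it was combined with divergence-free extensions of the velocity in~\cite{Laux} and~\cite{KroemerLaux}. The paper of Kroemer and Laux~\cite{KroemerLaux} is the closest predecessor of our uniqueness theorem. It gives a stability estimate for surface diffusion when the reference solution is a smooth solution in the plane, or a stationary one in any dimension.

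Our argument has three new ingredients. First, we write divergence-free test fields as divergences of skew-symmetric matrix fields. The relation between flux and curvature then becomes a linear identity in which the curvature does not appear. This identity passes to weak limits, and it turns the relative entropy estimate into a pointwise computation; no equation has to be solved on the weak interface. Second, we separate the two roles that the minimization plays in the schemes of~\cite{ATW} and~\cite{LS}. We minimize in a \emph{fixed} weak norm, only to produce an interface with known curvature, and then take an \emph{explicit} step with the flux of that interface. Third, we prove a compactness theorem that identifies the limiting flux in terms of the limiting set. It plays the role that the results of Sch\"atzle~\cite{Schaetzle} and R\"oger~\cite{Roeger} play for the Mullins--Sekerka equation, but it needs no bound on the curvature.

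\subsection{Description of the model}
Let $d\geq 2$ and let $\Omega=\R^d/(L\mathbb{Z})^d$ be a flat torus of arbitrary size $L$. For a set $A\subset\Omega$ of finite perimeter $P(A)$ we write $\chi_A$ for its indicator function, $\omega_A:=\Ha\llcorner\p^*A$, and $n_A$ for the inner unit normal, so that $\nabla\chi_A=n_A\omega_A$. For $p\in\Sph$ we set $\Pi_p:=\mathrm{Id}-p\otimes p$. Our conventions are $(\nabla Y)_{ik}=\p_kY_i$ for vector fields and $(\nabla\cdot\sa)_i=\sum_k\p_k\sa_{ik}$ for matrix fields.

If $A$ is smooth, we denote its mean curvature vector by $H_An_A$, and the tangential gradient and Laplacian by $\nS$ and $\Delta_\Sigma$. A smoothly evolving family $A(t)$ moves by surface diffusion if its velocity in the direction $n_A$ is
\begin{equation}\label{eq:SD}
V=-\Delta_\Sigma H_A.
\end{equation}
In terms of the flux $j:=\nS H_A$, this gives
\[
\frac{d}{dt}\int_{A}\zeta\,dx=\int_A\p_t\zeta\,dx-\int j\cdot\nabla\zeta\,d\omega_A,
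\qquad
\frac{d}{dt}P(A)=-\int|j|^2\,d\omega_A
\]
for all smooth test functions $\zeta$.

To express $j=\nS H_A$ without mentioning $H_A$, let $\sa$ be a smooth skew-symmetric matrix field and let $f\in C^2(\Omega)$. The field $\nabla\cdot(f\sa)=f\,\nabla\cdot\sa+\sa\nabla f$ is divergence-free. Hence every set of finite perimeter satisfies
\begin{equation}\label{eq:skew}
\int f\,(\nabla\cdot\sa)\cdot n_A\,d\omega_A=\int\nabla f\cdot\sa n_A\,d\omega_A .
\end{equation}
For smooth $A$ we take for $f$ an extension of $H_A$. Since $\sa n_A$ is tangential, the first variation formula gives
\begin{equation}\label{eq:GTsmooth}
\int\Pi_{n_A}:\nabla(\nabla\cdot\sa)\,d\omega_A=-\int j\cdot\sa n_A\,d\omega_A .
\end{equation}
Conversely, \eqref{eq:GTsmooth} determines the tangential field $j$ on a smooth interface, because $\sa=X\otimes n_A-n_A\otimes X$ satisfies $\sa n_A=X$ for every tangential field $X$.

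\section{Main results}

A varifold solution consists of sets $A(t)$, oriented varifolds $\mu_t$ and a flux $j$; see Definition~\ref{def:solution} below. We write $|\mu_t|$ for the mass measure of $\mu_t$ and $J_t$ for the projection of the vector measure $j\mu_t$ to $\Omega$. The nonnegative measure
\[
\ex_t:=|\mu_t|-\omega_{A(t)}
\]
is the \emph{excess area}, that is, the part of the varifold which the phase does not see.

\begin{theorem}[Global existence]\label{thm:existence}
Let $d\geq2$, let $A_0\subset\Omega$ be a set of finite perimeter, and let $\delta>0$. There exists a varifold solution $(A,\mu,j)$ of surface diffusion on $[0,\infty)$ with initial datum $A_0$ and the following properties.
\begin{enumerate}[label=\roman*),leftmargin=0.8cm]
\item \emph{(Regularity)} For a.e.\ $t$, the set $A(t)$ has differentiable curvature in the sense of Definition~\ref{def:curvature}. For every $T\geq0$,
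\begin{equation}\label{eq:intrinsicEnergy}
P(A(T))+\int_0^T\!\!\int|\nS H_{A(t)}|^2\,d\omega_{A(t)}\,dt\leq P(A_0).
\end{equation}
\item \emph{(Motion law)} There is a vector field $k$ with
\begin{equation}\label{eq:kbound}
\int_0^T\!\!\int|k|^2\,d\ex_t\,dt\leq 9\big(P(A_0)-P(A(T))\big)\quad\text{for all }T\geq 0
\end{equation}
such that $J_t=\nS H_{A(t)}\,\omega_{A(t)}+k\,\ex_t$ for a.e.\ $t$. In particular, in the sense of distributions,
\begin{equation}\label{eq:law}
\p_t\chi_A=\nabla\cdot\big(\nS H_A\,\omega_A+k\,\ex\big).
\end{equation}
\item \emph{(The planar case)} If $d=2$, then $k=0$. Moreover, for a.e.\ $t$, the reduced boundary of $A(t)$ is covered, up to a null set, by countably many closed curves of class $H^3$ and of finite total length.
\item \emph{(Small excess)} For a.e.\ $t$ we have $\ex_t(\Omega)\leq\delta$.
\end{enumerate}
\end{theorem}

The second theorem applies to all varifold solutions, not only to those of Theorem~\ref{thm:existence}.

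\begin{theorem}[Weak-strong uniqueness and stability]\label{thm:uniqueness}
Let $d\geq2$, and let $\A(t)\subset\Omega$, $t\in[0,T]$, be a smoothly evolving family of open sets whose boundaries are closed embedded hypersurfaces solving~\eqref{eq:SD}. There is a constant $C$, depending only on $\A$, such that every varifold solution $(A,\mu,j)$ with initial datum $A_0$ satisfies
\begin{equation}\label{eq:stability}
E[A,\mu|\A](t)\leq C\,E[A,\mu|\A](0)\quad\text{for a.e.\ }t\in(0,T).
\end{equation}
The error functional, defined in~\eqref{eq:error}, obeys
\begin{align}
\label{eq:coercive}
|A(t)\Delta\A(t)|^2+\ex_t(\Omega)&\leq C\,E[A,\mu|\A](t),\\
\label{eq:initial}
E[A,\mu|\A](0)&\leq P(A_0)-P(\A(0))+C|A_0\Delta\A(0)|.
\end{align}
If $A_0=\A(0)$, then for a.e.\ $t\in(0,T)$ we have $|A(t)\Delta\A(t)|=0$, $\mu_t=\omega_{\A(t)}\otimes\delta_{n_{\A(t)}}$ and $j=\nS H_{\A(t)}$.
\end{theorem}

We now give the two definitions.

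\begin{definition}[Varifold solutions of surface diffusion]\label{def:solution}
Consider sets $A(t)\subset\Omega$ with $\chi_A\in C([0,\infty);L^1(\Omega))$ and $A(0)=A_0$, a weakly measurable family $(\mu_t)_{t>0}$ of finite measures on $\Omega\times\Sph$, and a vector field $j=j(t,x,p)\in L^2(d\mu_t\,dt;\R^d)$ with $j\cdot p=0$. We call $(A,\mu,j)$ a \emph{varifold solution with initial datum $A_0$} if the following holds.
\begin{enumerate}[label=\roman*),leftmargin=0.8cm]
\item (Compatibility) For a.e.\ $t$ and all smooth vector fields $Y$,
\begin{equation}\label{eq:compat}
\int p\cdot Y\,d\mu_t=-\int_{A(t)}\nabla\cdot Y\,dx.
\end{equation}
\item (Conservation of mass) For all $T\geq0$ and all smooth $\zeta$,
\begin{equation}\label{eq:transport}
\int_{A(T)}\zeta(T)\,dx-\int_{A_0}\zeta(0)\,dx
=\int_0^T\!\!\int_{A(t)}\p_t\zeta\,dx\,dt-\int_0^T\!\!\int j\cdot\nabla\zeta\,d\mu_t\,dt.
\end{equation}
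\item (Flux law) For a.e.\ $t$ and all smooth skew-symmetric matrix fields $\sa$,
\begin{equation}\label{eq:GT}
\int\Pi_p:\nabla(\nabla\cdot\sa)\,d\mu_t=-\int j\cdot\sa p\,d\mu_t.
\end{equation}
\item (Energy dissipation inequality) For a.e.\ $T$,
\begin{equation}\label{eq:energy}
|\mu_T|(\Omega)+\int_0^T\!\!\int|j|^2\,d\mu_t\,dt\leq P(A_0).
\end{equation}
\end{enumerate}
\end{definition}

\begin{definition}[Differentiable curvature]\label{def:curvature}
A set $A$ of finite perimeter has \emph{differentiable curvature} if $\omega_A$-almost all of $\p^*A$ is covered by countably many Borel sets $E_m$ with the following property. Each $E_m$ lies in a $C^2$ hypersurface, and the mean curvature $H_A$ of this hypersurface with respect to $n_A$ agrees on $E_m$ with a function $f_m\in C^1(\Omega)$. We then set $\nS H_A:=\Pi_{n_A}\nabla f_m$ on $E_m$.
\end{definition}

Two $C^2$ hypersurfaces have the same curvature at almost every point of their intersection. Two $C^1$ functions have the same tangential gradient at almost every point of a rectifiable set at which they agree. So $H_A$ and $\nS H_A$ depend only on $A$, up to null sets.

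\begin{remark}
Classical solutions are varifold solutions. Conversely, by the discussion after~\eqref{eq:GTsmooth}, a varifold solution solves~\eqref{eq:SD} wherever it is the unit-density varifold of a smoothly evolving interface. The choice $\zeta=1$ in~\eqref{eq:transport} shows that the volume is conserved.
\end{remark}

\begin{remark}\label{rem:open}
For $d\geq3$ we do not prove that $k=0$. The additional flux vanishes wherever there is no excess area. In particular it vanishes during the lifespan of a classical solution, and under the analogue of the energy convergence assumption of~\cite{LS}. By~ii) and~iv), its total mass on $(0,T)$ is at most $3(\delta TP(A_0))^{1/2}$. Heuristically, the difference from the plane is that two nearby sheets can be joined by many small necks. Their fluxes may then add up rather than cancel. We do not know whether the flow produces such configurations.
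\end{remark}

\section{Overview of the strategy}

\subsection{An explicit scheme for the Moreau--Yosida envelope}
Fix an integer $q>\frac d2+2$. Let $\|\cdot\|_*$ be the norm of the dual space $H^{-q}(\Omega)$ of $H^q(\Omega)$, and let $\mathsf R\colon H^{-q}\to H^q$ be the Riesz isomorphism. Since $H^q$ embeds into $C^2$, there is a constant $C_*$ with
\begin{equation}\label{eq:embedding}
\|f\|_*\leq C_*\|f\|_{L^1},\qquad\|\nabla\cdot J\|_*\leq C_*|J|(\Omega)
\end{equation}
for all $f\in L^1(\Omega)$ and all vector measures $J$. For $\sigma>0$, the Moreau--Yosida envelope~\cite{Moreau} of the perimeter is
\begin{equation}\label{eq:envelope}
\mathcal E_\sigma(m):=\min_{A\subset\Omega}\Big\{P(A)+\frac1{2\sigma}\|m-\chi_A\|_*^2\Big\},\qquad m\in H^{-q}(\Omega).
\end{equation}
The minimum is attained, by compactness in $BV$.

The state of the scheme is a distribution $m$ rather than a set. Let $\tau:=\sigma^2$ and $m_0:=\chi_{A_0}$. Given $m_i$, choose any minimizer $A^i$ in~\eqref{eq:envelope} for $m=m_i$, and set
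\begin{equation}\label{eq:scheme}
w_i:=\frac1\sigma\mathsf R(m_i-\chi_{A^i}),\qquad
j_i:=\Pi_{n_{A^i}}\nabla w_i,\qquad
m_{i+1}:=m_i+\tau\,\nabla\cdot(j_i\,\omega_{A^i}).
\end{equation}
We say that a set $A$ of finite perimeter \emph{has curvature} $w\in C^2(\Omega)$ if
\begin{equation}\label{eq:EL}
\int\Pi_{n_A}:\nabla Y\,d\omega_A=-\int w\,n_A\cdot Y\,d\omega_A
\quad\text{for all }Y\in C^1(\Omega;\R^d).
\end{equation}

\begin{lemma}[Properties of the scheme]\label{lem:scheme}
Let $P_0:=P(A_0)$ and $\epsilon_\sigma:=\frac12C_*^2P_0\sigma$, and assume $\epsilon_\sigma\leq\frac12$. Then $A^i$ has curvature $w_i$. If $d=2$, its boundary is a finite disjoint union of embedded closed $C^3$ curves. Moreover, $\mathcal E_\sigma(m_0)\leq P_0$ and
\begin{equation}\label{eq:discreteEnergy}
\mathcal E_\sigma(m_{i+1})+(1-\epsilon_\sigma)\,\tau\int|j_i|^2\,d\omega_{A^i}\leq\mathcal E_\sigma(m_i).
\end{equation}
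\end{lemma}

Thus $j_i$ is exactly the tangential gradient of the curvature of $A^i$, and the energy inequality holds with an asymptotically sharp constant. We never need to know that $A^{i+1}$ is close to $A^i$ in any strong sense. The two sets may have different topology.

\subsection{Identification of the flux}
Lemma~\ref{lem:scheme} suffices to produce varifold solutions. The regularity of the limit and the motion law~\eqref{eq:law} come from the following statement at a fixed time. Let $c_2:=0$, and let $c_d:=3$ for $d\geq3$.

\begin{proposition}[Interfaces with bounded curvature gradient]\label{prop:compactness}
Let $A_l$, $l\in\mathbb N$, have curvature $w_l\in C^2(\Omega)$, and let $j_l:=\Pi_{n_{A_l}}\nabla w_l$. If $d=2$, assume that each $\p A_l$ is a finite disjoint union of embedded closed $C^3$ curves. Suppose that
\[
\chi_{A_l}\to\chi_A\text{ in }L^1,\qquad
\omega_{A_l}\wto\bar\omega,\qquad
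j_l\,\omega_{A_l}\wto\bar J,\qquad
\int|j_l|^2\,d\omega_{A_l}\to D<\infty .
\]
Then $A$ has differentiable curvature and $\int|\nS H_A|^2\,d\omega_A\leq D$. For every continuous vector field $X$,
\begin{equation}\label{eq:defect}
\Big|\int X\cdot d\bar J-\int X\cdot\nS H_A\,d\omega_A\Big|
\leq c_d\sqrt D\,\Big(\int|X|^2\,d(\bar\omega-\omega_A)\Big)^{\frac12}.
\end{equation}
If $d=2$, then $\p^*A$ is covered, up to a null set, by countably many closed $H^3$ curves of finite total length.
\end{proposition}

No bound on $w_l$ is assumed, and none follows from the hypotheses. For instance, $A_l$ may contain many small balls whose total area is of order one.

\subsection{A calibration with a skew-symmetric potential}
Let $\A$ be as in Theorem~\ref{thm:uniqueness}. Let $s(\cdot,t)$ be the signed distance to $\p\A(t)$, positive in $\A(t)$, and fix $r>0$ such that $s$ is smooth on $\{|s|<2r\}$. Choose $\bar\eta\in C_c^\infty((-1,1);[0,1])$ with $\bar\eta(z)\leq1-z^2$ on $[-1,1]$ and with equality near $z=0$. Choose a smooth, odd, nondecreasing function $\bar\vartheta$ with $\bar\vartheta(z)=z$ near $0$ and $\bar\vartheta=1$ on $[1,\infty)$. We define smooth fields on $\Omega\times[0,T]$ by
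\begin{equation}\label{eq:calibration}
\begin{gathered}
\xi:=\bar\eta(s/r)\nabla s,\qquad\vartheta:=-\bar\vartheta(s/r),\qquad\varphi:=-\nabla\cdot\xi,\\
\sa:=\nabla\varphi\otimes\xi-\xi\otimes\nabla\varphi,\qquad B:=\nabla\cdot\sa,
\end{gathered}
\end{equation}
and write $D_t:=\p_t+B\cdot\nabla$. The fields $\xi$, $\varphi$ and $B$ extend the normal, the curvature and the velocity of $\p\A$, and $\nabla\cdot B=0$. The error functional is
\begin{equation}\label{eq:error}
E[A,\mu|\A]:=E_{rel}+E_{vol},
\end{equation}
where
\[
E_{rel}(t):=\int(1-p\cdot\xi)\,d\mu_t,\qquad
E_{vol}(t):=\int_{A(t)\Delta\A(t)}|\vartheta|\,dx=\int(\chi_{A}-\chi_{\A})\,\vartheta\,dx .
\]
At $t=0$ it is evaluated with $\mu_0:=\omega_{A_0}\otimes\delta_{n_{A_0}}$. Finally, we set
\begin{equation}\label{eq:R}
R(x,t,p):=p\cdot D_t\xi+p\cdot(\nabla B)(p-\xi).
\end{equation}

\begin{lemma}[Preliminary relative entropy inequality]\label{lem:entropy}
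Every varifold solution satisfies, for a.e.\ $T'\in(0,T)$,
\begin{align}
\label{eq:Erel}
E_{rel}(T')&\leq E_{rel}(0)-\int_0^{T'}\!\!\int\big((j-\nabla\varphi)\cdot(j-\sa p)+R\big)\,d\mu_t\,dt,\\
\label{eq:Evol}
E_{vol}(T')&=E_{vol}(0)+\int_0^{T'}\!\!\int(\chi_A-\chi_\A)D_t\vartheta\,dx\,dt
-\int_0^{T'}\!\!\int\nabla\vartheta\cdot(j-\sa p)\,d\mu_t\,dt .
\end{align}
\end{lemma}

The right-hand sides are controlled by pointwise estimates that do not involve the weak solution.

\begin{lemma}[Estimates for the calibration]\label{lem:calibration}
On $\p\A$ we have $\sa n_\A=\nS H_\A$. There is a constant $C$, depending only on $\A$, such that for all $(x,t)$ and all $p\in\Sph$,
\begin{align}
\label{eq:cal1}
|p-\xi|^2+\min\{s^2/r^2,1\}&\leq2(1-p\cdot\xi),\\
\label{eq:cal2}
|\Pi_p\nabla\varphi-\sa p|^2+|\Pi_p\nabla\vartheta|^2+|R|&\leq C(1-p\cdot\xi),\\
\label{eq:cal3}
|D_t\vartheta|&\leq C|\vartheta| .
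\end{align}
\end{lemma}

\section{Proofs of Theorems~\ref{thm:existence} and~\ref{thm:uniqueness}}

\subsection{Proof of Theorem~\ref{thm:existence}}
For $t\in[i\tau,(i+1)\tau)$ we set $A^\sigma(t):=A^i$ and $j^\sigma(t):=j_i$. We abbreviate $\omega^\sigma_t:=\omega_{A^\sigma(t)}$ and $D^\sigma(t):=\int|j^\sigma(t)|^2\,d\omega^\sigma_t$. Let $m^\sigma$ be the piecewise affine interpolation of the $m_i$, so that
\begin{equation}\label{eq:approxTransport}
\p_tm^\sigma=\nabla\cdot(j^\sigma\omega^\sigma),\qquad m^\sigma(0)=\chi_{A_0}.
\end{equation}
Summing~\eqref{eq:discreteEnergy} gives $P(A^i)\leq P_0$, $\|m_i-\chi_{A^i}\|_*^2\leq2\sigma P_0$, and
\begin{equation}\label{eq:approxEnergy}
P(A^\sigma(T+\tau))+(1-\epsilon_\sigma)\int_0^TD^\sigma\,dt\leq P_0\quad\text{for all }T\geq0 .
\end{equation}
The proof has five steps.

\textit{Step 1: Compactness.}
By~\eqref{eq:embedding}, \eqref{eq:approxTransport} and~\eqref{eq:approxEnergy},
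\[
\|m^\sigma(t)-m^\sigma(t')\|_*\leq C_*P_0\sqrt{2|t-t'|}.
\]
Consequently $\sup_t\|m^\sigma(t)-\chi_{A^\sigma(t)}\|_*\to0$ as $\sigma\to0$. The set $\{\chi_A:P(A)\leq P_0\}$ is compact in $L^1$, so the topologies of $L^1$ and $H^{-q}$ agree on it. By the Arzel\`a--Ascoli theorem there are a sequence $\sigma\to0$ and sets $A(t)$ such that
\[
\chi_{A^\sigma(t)}\to\chi_{A(t)}\text{ in }L^1,\qquad m^\sigma(t)\to\chi_{A(t)}\text{ in }H^{-q},
\]
locally uniformly in $t$. The curve $\chi_A$ is continuous in $L^1$, and $A(0)=A_0$. From~\eqref{eq:approxEnergy} and the lower semicontinuity of the perimeter we obtain
\begin{equation}\label{eq:limsupD}
\limsup_{\sigma\to0}\int_0^TD^\sigma\,dt\leq P_0-P(A(T))\quad\text{for all }T\geq0 .
\end{equation}

Let $\mu^\sigma:=dt\otimes\omega^\sigma_t\otimes\delta_{n_{A^\sigma(t)}}$. Along a further subsequence, $\mu^\sigma\wto\mu$ and $j^\sigma\mu^\sigma\wto j\mu$, and $\int|j|^2\,d\mu$ is lower semicontinuous on open time intervals~\cite[Example~2.36]{AFP}. The time marginals of $\mu^\sigma$ are bounded by $P_0\,dt$. Hence $\mu=dt\otimes\mu_t$. By the Cauchy--Schwarz inequality, the measures $j^\sigma\mu^\sigma$ do not concentrate in time either.

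\textit{Step 2: The limit is a varifold solution.}
The approximations satisfy $j^\sigma\cdot p=0$ and~\eqref{eq:compat}. They also satisfy~\eqref{eq:GT}, by~\eqref{eq:EL} with $Y=\nabla\cdot\sa$ and~\eqref{eq:skew} with $f=w_i$. These identities are linear in $(\chi_{A^\sigma},\mu^\sigma,j^\sigma\mu^\sigma)$. They pass to the limit after integration against a test function of time, and a countable dense family of test fields then gives them for a.e.\ $t$. Likewise, \eqref{eq:transport} follows from~\eqref{eq:approxTransport}. Averaging~\eqref{eq:approxEnergy} over $T\in(T_1,T_2)$ and letting $\sigma\to0$ gives
\[
\frac1{T_2-T_1}\int_{T_1}^{T_2}|\mu_t|(\Omega)\,dt+\int_0^{T_1}\!\!\int|j|^2\,d\mu_t\,dt\leq P_0 .
\]
This implies~\eqref{eq:energy}.

\textit{Step 3: Regularity.}
By Fatou's lemma, $\liminf_\sigma D^\sigma(t)<\infty$ for a.e.\ $t$. For such $t$ we apply Proposition~\ref{prop:compactness} along a subsequence that realizes the lower limit. We find that $A(t)$ has differentiable curvature and that
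\begin{equation}\label{eq:liminfD}
\int|\nS H_{A(t)}|^2\,d\omega_{A(t)}\leq\liminf_{\sigma\to0}D^\sigma(t).
\end{equation}
We also obtain the second assertion of~iii).

The field $\nS H_{A(t)}(x)$ has a version that is jointly measurable in $(t,x)$. Indeed, $\omega_{A(t)}$ and $n_{A(t)}$ depend on $t$ in a Borel way. If a Borel function $f(t,\cdot)$ agrees piecewise with $C^1$ functions, then at almost every $x$ its tangential gradient is the unique tangential zero of
\[
g\mapsto\limsup_{\rho\to0}\rho^{1-d}\int_{B_\rho(x)}\min\Big\{1,\frac{|f(t,y)-f(t,x)-g\cdot(y-x)|}{\rho}\Big\}\,d\omega_{A(t)}(y).
\]
This expression is Borel in $(t,x)$ and continuous in $g$, so its zero is measurable. We apply this first to the components of $n_A$, whose tangential divergence is $-H_A$, and then to $H_A$. Now~\eqref{eq:intrinsicEnergy} follows from~\eqref{eq:limsupD}, \eqref{eq:liminfD} and Fatou's lemma.

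\textit{Step 4: The motion law.}
Fix $T>0$ and $X\in C_c((0,T)\times\Omega;\R^d)$. For $t\in(0,T)$ let
\begin{align*}
F^\sigma(t):={}&\int X\cdot j^\sigma\,d\omega^\sigma_t-\int X\cdot\nS H_{A(t)}\,d\omega_{A(t)}\\
&-\frac{c_d^2}2\int|X|^2\,d(\omega^\sigma_t-\omega_{A(t)})-\frac12D^\sigma(t).
\end{align*}
The first term is at most $\|X\|_\infty(P_0D^\sigma(t))^{1/2}$. Together with~\eqref{eq:intrinsicEnergy}, this shows that $F^\sigma$ is bounded above by an integrable function independent of $\sigma$.

We claim that $\limsup_\sigma F^\sigma(t)\leq0$ for a.e.\ $t$. Along a subsequence with $D^\sigma(t)\to\infty$ we have $F^\sigma(t)\to-\infty$. Every subsequence on which $D^\sigma(t)$ is bounded has a further subsequence to which Proposition~\ref{prop:compactness} applies. Along it, $\lim F^\sigma(t)\leq0$ by~\eqref{eq:defect} and Young's inequality. This proves the claim.

Fatou's lemma and~\eqref{eq:limsupD} now give
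\[
\int_0^T\!\!\int X\cdot d\big(J_t-\nS H_{A(t)}\,\omega_{A(t)}\big)\,dt
\leq\frac{c_d^2}2\int_0^T\!\!\int|X|^2\,d\ex_t\,dt+\frac12\big(P_0-P(A(T))\big).
\]
We replace $X$ by $\lambda X$ and optimize over $\lambda>0$. The left-hand side is then bounded by
\[
c_d\big(P_0-P(A(T))\big)^{\frac12}\|X\|_{L^2(d\ex_t\,dt)} .
\]
The Riesz representation theorem yields~ii). Since $c_2=0$, it also yields $k=0$ in the plane.

\textit{Step 5: Small excess.}
Consider the function
\[
\gamma(t):=P_0-\int_0^t\!\!\int|j|^2\,d\mu_{t'}\,dt'-P(A(t)).
\]
It is upper semicontinuous and vanishes at $t=0$. By~\eqref{eq:energy}, $\ex_t(\Omega)\leq\gamma(t)$ for a.e.\ $t$. If $\gamma<\delta$ everywhere, we are done. Otherwise there is a first time $t_1$ with $\gamma(t_1)\geq\delta$, and $t_1>0$. We keep the solution on $[0,t_1]$ and restart the construction from $A(t_1)$. Since
\[
P(A(t_1))+\int_0^{t_1}\!\!\int|j|^2\,d\mu_t\,dt\leq P_0-\delta,
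\]
the concatenation is again a varifold solution. Properties i)--iii) are preserved, because the estimates~\eqref{eq:intrinsicEnergy} and~\eqref{eq:kbound} add up over consecutive intervals. Each restart lowers the initial perimeter by at least $\delta$. The procedure therefore ends after finitely many restarts, and the resulting solution satisfies~iv). \qed

\subsection{Proof of Theorem~\ref{thm:uniqueness}}
\textit{Step 1: Stability.}
The vector $z:=j-\sa p$ is orthogonal to $p$. Hence, by Young's inequality and~\eqref{eq:cal2},
\begin{align*}
-(j-\nabla\varphi)\cdot z-\nabla\vartheta\cdot z-R
&=-|z|^2+z\cdot\big(\Pi_p\nabla\varphi-\sa p-\Pi_p\nabla\vartheta\big)-R\\
&\leq-\tfrac12|z|^2+C(1-p\cdot\xi).
\end{align*}
We add~\eqref{eq:Erel} and~\eqref{eq:Evol}, and use~\eqref{eq:cal3}. For a.e.\ $T'\in(0,T)$ this gives
\begin{equation}\label{eq:gronwall}
\begin{aligned}
&E[A,\mu|\A](T')+\frac12\int_0^{T'}\!\!\int|j-\sa p|^2\,d\mu_t\,dt\\
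&\qquad\leq E[A,\mu|\A](0)+C\int_0^{T'}E[A,\mu|\A](t)\,dt .
\end{aligned}
\end{equation}
Gr\"onwall's inequality implies~\eqref{eq:stability}.

\textit{Step 2: Coercivity and uniqueness.}
By~\eqref{eq:compat} and $|\xi|\leq1$,
\[
E_{rel}=|\mu_t|(\Omega)-\int n_A\cdot\xi\,d\omega_A\geq\ex_t(\Omega).
\]
For $0<\rho\leq r$ we split $A\Delta\A$ according to whether $|s|<\rho$. This gives $|A\Delta\A|\leq C\rho+CE_{vol}/\rho$, and optimizing in $\rho$ gives $|A\Delta\A|^2\leq CE_{vol}$. This proves~\eqref{eq:coercive}. Since $P(\A)=\int_\A\varphi\,dx$, we have
\[
E[A,\mu|\A](0)=P(A_0)-P(\A(0))+\int(\chi_{A_0}-\chi_{\A(0)})(\vartheta-\varphi)\,dx,
\]
which proves~\eqref{eq:initial}.

If $A_0=\A(0)$, the error vanishes for a.e.\ $t$. Then $A(t)=\A(t)$ and $\ex_t=0$ by~\eqref{eq:coercive}, and $p=\xi$ holds $\mu_t$-a.e.\ by~\eqref{eq:cal1}. Finally, \eqref{eq:gronwall} and Lemma~\ref{lem:calibration} show that $j=\sa n_\A=\nS H_\A$. \qed

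\section{Estimates for the scheme and for the relative entropy}

\subsection{Proof of Lemma~\ref{lem:scheme}: Properties of the scheme}
We denote the scalar product of $H^{-q}$ by $(\cdot,\cdot)_*$, and the pairing of $H^{-q}$ with $H^q$ by $\langle\cdot,\cdot\rangle$.

\textit{Step 1: Curvature and regularity.}
Let $A_\theta$ be the image of $A^i$ under the flow of a smooth vector field $Y$ at time $\theta$. Then $\|\chi_{A_\theta}-\chi_{A^i}\|_*\leq C_*|A_\theta\Delta A^i|=O(\theta)$. Therefore
\[
\frac1{2\sigma}\|m_i-\chi_{A_\theta}\|_*^2=\frac1{2\sigma}\|m_i-\chi_{A^i}\|_*^2-\int(\chi_{A_\theta}-\chi_{A^i})\,w_i\,dx+O(\theta^2).
\]
By minimality, the first variation of the perimeter equals
\[
\int_{A^i}\nabla\cdot(w_iY)\,dx=-\int w_i\,n_{A^i}\cdot Y\,d\omega_{A^i}.
\]
This is~\eqref{eq:EL}, which extends to $Y\in C^1$ by approximation.

By~\eqref{eq:embedding}, the second term in~\eqref{eq:envelope} is a Lipschitz function of $\chi_A\in L^1$. Thus $P(A^i)\leq P(A')+\Lambda|A^i\Delta A'|$ for some $\Lambda$ and all sets $A'$. In the plane, the boundary of such a set is a compact embedded $C^{1,\alpha}$ manifold~\cite[Theorems~21.8 and~28.1]{Maggi}. It is of class $C^3$ because its curvature is $w_i\in C^2$.

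\textit{Step 2: Energy inequality.}
The competitor $A_0$ shows that $\mathcal E_\sigma(m_0)\leq P_0$. Suppose inductively that $\mathcal E_\sigma(m_i)\leq P_0$, so that $P(A^i)\leq P_0$. We use $A^i$ as a competitor for $m_{i+1}$ and expand the square:
\[
\mathcal E_\sigma(m_{i+1})\leq\mathcal E_\sigma(m_i)+\frac1\sigma(m_{i+1}-m_i,m_i-\chi_{A^i})_*+\frac1{2\sigma}\|m_{i+1}-m_i\|_*^2 .
\]
By~\eqref{eq:scheme}, the middle term equals
\[
\tau\langle\nabla\cdot(j_i\,\omega_{A^i}),w_i\rangle=-\tau\int|j_i|^2\,d\omega_{A^i}.
\]
By~\eqref{eq:embedding} and the Cauchy--Schwarz inequality, the last term is at most
\[
\frac{\tau^2}{2\sigma}C_*^2P_0\int|j_i|^2\,d\omega_{A^i}=\epsilon_\sigma\tau\int|j_i|^2\,d\omega_{A^i}.
\]
This proves~\eqref{eq:discreteEnergy} and completes the induction. \qed

\subsection{Proof of Lemma~\ref{lem:entropy}: Preliminary relative entropy inequality}
By~\eqref{eq:compat}, the identity~\eqref{eq:skew} remains true with $(p,\mu_t)$ in place of $(n_A,\omega_A)$. In particular,
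\begin{equation}\label{eq:skewmu}
\int f\,B\cdot p\,d\mu_t=\int\nabla f\cdot\sa p\,d\mu_t\quad\text{for all smooth }f .
\end{equation}

\textit{Step 1: Proof of~\eqref{eq:Erel}.}
By~\eqref{eq:compat}, $E_{rel}(t)=|\mu_t|(\Omega)-\int_{A(t)}\varphi\,dx$. We use~\eqref{eq:energy}, then~\eqref{eq:transport} with $\zeta=\varphi$, and then~\eqref{eq:compat} with $Y=\p_t\xi$. This gives
\begin{equation}\label{eq:start}
E_{rel}(T')\leq E_{rel}(0)-\int_0^{T'}\!\!\int\big(j\cdot(j-\nabla\varphi)+p\cdot\p_t\xi\big)\,d\mu_t\,dt .
\end{equation}
Since $\nabla\cdot B=0$, we have
\[
\nabla\cdot(\xi\otimes B-B\otimes\xi)=(B\cdot\nabla)\xi-(\nabla B)\xi+\varphi B .
\]
As the divergence of a skew-symmetric field, this vector field is divergence-free. Hence~\eqref{eq:compat} and~\eqref{eq:skewmu} yield
\[
\int p\cdot\big((B\cdot\nabla)\xi-(\nabla B)\xi\big)\,d\mu_t=-\int\varphi\,B\cdot p\,d\mu_t=-\int\nabla\varphi\cdot\sa p\,d\mu_t .
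\]
For the field $\sa$ of~\eqref{eq:calibration}, the flux law~\eqref{eq:GT} reads
\[
\int p\cdot(\nabla B)p\,d\mu_t=\int j\cdot\sa p\,d\mu_t .
\]
Adding the last two identities and recalling~\eqref{eq:R}, we find
\[
\int p\cdot\p_t\xi\,d\mu_t=\int\big(R-(j-\nabla\varphi)\cdot\sa p\big)\,d\mu_t .
\]
Inserting this into~\eqref{eq:start} proves~\eqref{eq:Erel}.

\textit{Step 2: Proof of~\eqref{eq:Evol}.}
Since $\vartheta=0$ on $\p\A$, we have $\frac d{dt}\int_\A\vartheta\,dx=\int_\A\p_t\vartheta\,dx$. So~\eqref{eq:transport} gives
\[
E_{vol}(T')=E_{vol}(0)+\int_0^{T'}\!\!\int(\chi_A-\chi_\A)\,\p_t\vartheta\,dx\,dt-\int_0^{T'}\!\!\int j\cdot\nabla\vartheta\,d\mu_t\,dt .
\]
Write $\p_t\vartheta=D_t\vartheta-\nabla\cdot(\vartheta B)$. Using again that $\vartheta=0$ on $\p\A$, together with~\eqref{eq:compat} and~\eqref{eq:skewmu}, we get
\[
-\int(\chi_A-\chi_\A)\,\nabla\cdot(\vartheta B)\,dx=\int\vartheta\,B\cdot p\,d\mu_t=\int\nabla\vartheta\cdot\sa p\,d\mu_t .
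\]
This proves~\eqref{eq:Evol}. \qed

\subsection{Proof of Lemma~\ref{lem:calibration}: Estimates for the calibration}
Let $\varrho:=\min\{|s|/r,1\}$.

\textit{Step 1: Estimates at a fixed time.}
We have
\begin{equation}\label{eq:twoe}
2(1-p\cdot\xi)=|p-\xi|^2+(1-|\xi|^2),
\end{equation}
and $1-|\xi|^2\geq1-|\xi|\geq\varrho^2$. This proves~\eqref{eq:cal1}. Next, $\sa p=(\xi\cdot p)\nabla\varphi-(\nabla\varphi\cdot p)\xi$. Therefore
\begin{equation}\label{eq:mismatch}
\Pi_p\nabla\varphi-\sa p=\big(p\cdot(p-\xi)\big)\nabla\varphi-(\nabla\varphi\cdot p)(p-\xi),
\end{equation}
which is bounded by $C|p-\xi|$. The gradient of $\vartheta$ vanishes unless $|s|<r$. In that region it is a bounded multiple of $\nabla s$, and
\[
|\Pi_p\nabla s|\leq|\nabla s-p|\leq|p-\xi|+C\varrho .
\]
In view of~\eqref{eq:cal1}, the first two terms in~\eqref{eq:cal2} obey the asserted bound.

\textit{Step 2: The field $B$ transports the interface.}
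On $\p\A$ we have $\xi=n_\A$ and $\varphi=-\Delta s=H_\A$. So~\eqref{eq:mismatch} gives $\sa n_\A=\nS H_\A$. By~\eqref{eq:skew}, for all smooth $f$,
\[
\int f\,B\cdot n_\A\,d\omega_\A=\int\nS f\cdot\nS H_\A\,d\omega_\A=-\int f\,\Delta_\Sigma H_\A\,d\omega_\A .
\]
Hence $B\cdot n_\A=V$ by~\eqref{eq:SD}. Since $\p_ts=-V$ on $\p\A$, the function $D_ts$ vanishes there. Thus $D_ts=\beta s$ on $\{|s|<2r\}$, with a smooth function $\beta$. This implies~\eqref{eq:cal3}.

\textit{Step 3: Estimate for $R$.}
Regrouping terms in~\eqref{eq:R}, we obtain
\[
R=(p-\xi)\cdot\big(D_t\xi+(\nabla B)^{\mathsf T}\xi\big)+\xi\cdot D_t\xi+(p-\xi)\cdot(\nabla B)(p-\xi).
\]
The last term is bounded by $C|p-\xi|^2$. For the second term we have
\[
\xi\cdot D_t\xi=\bar\eta(s/r)\,\bar\eta'(s/r)\,\beta\,s/r=O(\varrho^2),
\]
since $\bar\eta'(0)=0$. For the first term, write $\xi=\nabla(\Psi(s))$ with $\Psi'=\bar\eta(\cdot/r)$. Then
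\[
D_t\xi+(\nabla B)^{\mathsf T}\xi=\nabla\big(D_t\Psi(s)\big)=\nabla\big(\bar\eta(s/r)\,\beta\,s\big)=\beta\xi+O(\varrho),
\]
where terms containing $\beta$ are extended by zero outside $\{|s|<r\}$. Finally, $(p-\xi)\cdot\xi=(1-|\xi|^2)-(1-p\cdot\xi)$, and by~\eqref{eq:twoe} this is at most $1-p\cdot\xi$ in absolute value. Together with~\eqref{eq:cal1}, these estimates give $|R|\leq C(1-p\cdot\xi)$. \qed

\section{Proof of Proposition~\ref{prop:compactness}: Identification of the flux}

\subsection{Strategy for the proof of Proposition~\ref{prop:compactness}}
We record the normal, the curvature and the flux of $\p^*A_l$ in a single measure, in the spirit of Hutchinson's measure-function pairs~\cite{Hutchinson}. Let $\nu_l$ be the image of $\omega_{A_l}$ under the map
\[
x\mapsto(x,n_{A_l}(x),w_l(x),j_l(x))\in\Omega\times\Sph\times[-\infty,\infty]\times\R^d .
\]
We denote points of the target space by $(x,p,h,j)$. The masses of $\nu_l$ and the second moments in $j$ are bounded. So, along a subsequence, $\nu_l$ converges to a measure $\nu$, when tested against continuous functions of at most linear growth in $j$. The projections of $\nu$, $p\nu$ and $j\nu$ to $\Omega$ are $\bar\omega$, $\nabla\chi_A$ and $\bar J$. Moreover, $j\cdot p=0$ holds $\nu$-a.e., and $\int|j|^2\,d\nu\leq D$. We write
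\[
\nu^f:=\nu\llcorner\{|h|<\infty\}
\]
for the part of finite curvature.

We use three results from geometric measure theory. They are local, so they apply on the torus. All varifolds and currents below have dimension $d-1$.
\begin{enumerate}[label=(G\arabic*),leftmargin=1.1cm]
\item (Allard~\cite[6.4]{Allard}) A limit of integral varifolds with uniformly bounded masses and first variations is an integral varifold with bounded first variation.
\item (Menne~\cite[Theorem~1]{Menne}) Let $V$ be an integral varifold with locally bounded first variation, and let $-\mathbf h$ be the density of the absolutely continuous part of $\delta V$ with respect to the mass measure $\|V\|$. Then $\|V\|$ is carried by countably many $C^2$ hypersurfaces. On each of them, $\mathbf h$ agrees $\|V\|$-a.e.\ with the mean curvature vector of the hypersurface.
\item (Federer and Fleming~\cite{FedererFleming}; see~\cite[27.3]{Simon}) A weak limit of integer rectifiable cycles with uniformly bounded masses is integer rectifiable.
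\end{enumerate}

We first show that the part of infinite curvature does not contribute to the boundary of $A$.

\begin{lemma}[Infinite curvature is invisible]\label{lem:invisible}
The projection of $p\nu^f$ to $\Omega$ is $\nabla\chi_A$. Moreover, for all $\phi\in C^1_c(\R)$ and $Y\in C^1(\Omega;\R^d)$,
\begin{equation}\label{eq:renormalized}
\int\Big(\phi(h)\big(\Pi_p:\nabla Y+h\,p\cdot Y\big)+\phi'(h)\,j\cdot Y\Big)\,d\nu^f=0 .
\end{equation}
\end{lemma}

Next we cut the interfaces along level sets of their curvature. For most levels, the pieces have bounded first variation, so that (G1) and (G2) apply.

\begin{lemma}[Structure of the part of finite curvature]\label{lem:structure}
There is a Borel set $M\supset\p^*A$ which, up to an $\Ha$-null set, is contained in countably many $C^2$ hypersurfaces, and there is a disintegration $\nu^f=\Ha\llcorner M\otimes\nu_x$, with the following properties. Let $n_M$ be a Borel unit normal of $M$ with $n_M=n_A$ on $\p^*A$, and let $H_M$ be the mean curvature of the covering hypersurfaces with respect to $n_M$. For $\Ha$-a.e.\ $x\in M$, the measure $\nu_x$ is concentrated on $\{p=\pm n_M(x)\}$ and on finitely many values $h=h_i(x)$. The quantities
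\begin{gather*}
N_i:=\nu_x(\{h=h_i\}),\qquad
S_i:=\int_{\{h=h_i\}}p\cdot n_M\,d\nu_x,\\
g_i:=\int_{\{h=h_i\}}(p\cdot n_M)\,j\,d\nu_x
\end{gather*}
satisfy $N_i\in\{1,2,\dots\}$ and
\begin{equation}\label{eq:atoms}
N_i\,H_M=S_i\,h_i .
\end{equation}
\end{lemma}

One should think of $N_i$ as the number of sheets with curvature $h_i$ that pass through $x$, and of $S_i$ as the same number counted with orientation. To differentiate $h_i$, we view the graph of $w_l$ over $\p^*A_l$ as a cycle in $\Omega\times\R$ and apply (G3).

\begin{lemma}[Differentiability of the curvature]\label{lem:graph}
For $\Ha$-a.e.\ $x\in M$ the numbers $S_i(x)$ are integers. Up to an $\Ha$-null set, $\{S_i\neq0\}$ is a countable union of Borel sets on each of which
\[
h_i=f\quad\text{and}\quad\Pi_{n_M}\nabla f=g_i/S_i
\]
for some $f\in C^1(\Omega)$.
\end{lemma}

These three lemmas give~\eqref{eq:defect} with the constant $3$. In the plane, the components of the interface can be followed one by one, and we obtain more.

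\begin{lemma}[No additional flux in the plane]\label{lem:plane}
If $d=2$, then $\bar J=\nS H_A\,\omega_A$. Moreover, $\p^*A$ is covered, up to a null set, by countably many closed $H^3$ curves of finite total length.
\end{lemma}

\subsection{Proofs}
In this subsection, $C$ denotes constants that do not depend on $l$.

\begin{proof}[Proof of Lemma~\ref{lem:invisible}]
For $\phi\in C^1(\R)$, we test~\eqref{eq:EL} with $\phi(w_l)Y$ and obtain
\begin{equation}\label{eq:renormalizedl}
\int\Big(\phi(h)\big(\Pi_p:\nabla Y+h\,p\cdot Y\big)+\phi'(h)\,j\cdot Y\Big)\,d\nu_l=0 .
\end{equation}
For compactly supported $\phi$, the limit $l\to\infty$ gives~\eqref{eq:renormalized}.

Now let $\psi\colon\R\to[0,1]$ be smooth, with $\psi=0$ on $[-1,1]$ and $\psi=1$ outside $[-2,2]$. For $K\geq1$, take $\phi(h)=\psi(h/K)/h$ in~\eqref{eq:renormalizedl}. Since $|\phi|+|\phi'|\leq C/K$, we get
\[
\Big|\int\psi(h/K)\,p\cdot Y\,d\nu_l\Big|\leq\frac CK\|Y\|_{C^1}.
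\]
Letting first $l\to\infty$ and then $K\to\infty$ shows that $\int_{\{|h|=\infty\}}p\cdot Y\,d\nu=0$ for all $Y$. This proves the first assertion.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
For $a<b$, let $V_l^{a,b}$ and $V^{a,b}$ be the unoriented varifolds induced by the restrictions of $\nu_l$ and $\nu$ to $\{a<h<b\}$. The varifold $V_l^{a,b}$ is integral, since it is the unit-density varifold of $\p^*A_l\cap\{a<w_l<b\}$.

\textit{Step 1: Integrality.}
Let $\kappa_l$ be the $h$-marginal of $|j|\nu_l$, and let
\[
L_l(z):=\limsup_{\epsilon\to0}\frac1{2\epsilon}\kappa_l([z-\epsilon,z+\epsilon]).
\]
Then $\int_\R L_l\,dz\leq\kappa_l(\R)\leq C$. In~\eqref{eq:renormalizedl}, let $\phi$ increase to the indicator function of $(a,b)$, with $|\phi'|\leq2/\epsilon$ on $[a,a+\epsilon]\cup[b-\epsilon,b]$ and $\phi'=0$ elsewhere. This gives
\[
|\delta V_l^{a,b}|(\Omega)\leq C\big(|a|+|b|+L_l(a)+L_l(b)\big).
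\]
By Fatou's lemma, almost every pair $a<b$ satisfies
\[
\liminf_{l\to\infty}\big(L_l(a)+L_l(b)\big)<\infty\qquad\text{and}\qquad\nu(\{h=a\}\cup\{h=b\})=0 .
\]
For such a pair, $V_l^{a,b}\to V^{a,b}$. By (G1), the varifold $V^{a,b}$ is integral and has bounded first variation.

We exhaust $\R$ by such intervals and apply (G2). It follows that the projection of $\nu^f$ to $\Omega$ is absolutely continuous with respect to $\Ha\llcorner M$, for a Borel set $M$ that is covered by countably many $C^2$ hypersurfaces. By Lemma~\ref{lem:invisible}, $M$ contains $\Ha$-almost all of $\p^*A$, and we add the remaining null set to $M$. Since the varifolds $V^{a,b}$ are rectifiable, we have $p=\pm n_M(x)$ for $\nu^f$-almost all points. In particular,
\begin{equation}\label{eq:tangential}
j\cdot n_M=0\qquad\nu^f\text{-a.e.}
\end{equation}

\textit{Step 2: The cuts do not contribute to the normal part of the first variation.}
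Let $\kappa$ be the $h$-marginal of $|j|\nu^f$, and let $\kappa'$ be the density of its absolutely continuous part. Disintegrate $|j|\nu^f=\int\rho_z\,d\kappa(z)$. Let $\beta_z$ be the projection of $\kappa'(z)\frac j{|j|}\rho_z$ to $\Omega$. For a.e.\ $z$, this is a finite vector measure, and $n_M\cdot\beta_z=0$ by~\eqref{eq:tangential}.

For a fixed $Y$, the $h$-marginal of $(j\cdot Y)\nu^f$ is a signed measure on $\R$ whose derivative equals $\int Y\cdot d\beta_z$ at a.e.\ $z$. Take for $\phi$ in~\eqref{eq:renormalized} a mollification of the indicator function of $(a,b)$, and let the mollification parameter tend to zero. For a.e.\ $a<b$ we obtain
\begin{equation}\label{eq:firstVariation}
\delta V^{a,b}(Y)=-\int_{\{a<h<b\}}h\,p\cdot Y\,d\nu-\int Y\cdot d\beta_a+\int Y\cdot d\beta_b .
\end{equation}
This holds first for a countable dense set of fields $Y$, and then for all $Y$. We multiply the measure $\delta V^{a,b}$ by $n_M$, which removes the last two terms. Then (G2) gives
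\begin{equation}\label{eq:averaged}
H_M(x)\,\nu_x(\{a<h<b\})=\int_{\{a<h<b\}}h\,(p\cdot n_M)\,d\nu_x\quad\text{for a.e.\ }x\in M .
\end{equation}

\textit{Step 3: Conclusion.}
There is a countable dense set $I\subset\R$ such that Steps~1 and~2 apply to all pairs $a<b$ in $I$. For example, a sequence of independent Gaussian points has this property almost surely. For a.e.\ $x$, the $h$-marginal of $\nu_x$ is a finite measure that does not charge $I$ and gives integer mass to every interval with endpoints in $I$. Such a measure is a finite sum of atoms with integer weights. We list the atoms $h_i(x)$ in increasing order, so that they are Borel functions. Applying~\eqref{eq:averaged} to an interval that contains only one atom gives~\eqref{eq:atoms}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
Let $G_l$ be the push-forward of the boundary current of $A_l$ under the embedding $x\mapsto(x,w_l(x))$ of $\Omega$ into $\Omega\times\R$. It is an integer rectifiable cycle of mass
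\[
\int\sqrt{1+|j_l|^2}\,d\omega_{A_l}\leq C .
\]
Let $e_1,\dots,e_{d-1}$ be an orthonormal basis of $p^\perp$, oriented by $p$, and let $e_*$ be the unit vector in the direction of the factor $\R$. Define the $(d{-}1)$-vector
\[
\Xi(p,j):=\bigwedge_{m=1}^{d-1}\big(e_m+(j\cdot e_m)\,e_*\big).
\]
It is continuous, odd in $p$ and affine in $j$, and $|\Xi(p,j)|^2=1+|j|^2$ if $j\perp p$. By the area formula, $G_l(\alpha)=\int\langle\alpha(x,h),\Xi(p,j)\rangle\,d\nu_l$ for every compactly supported form $\alpha$. Hence $G_l$ converges to the current
\[
G(\alpha)=\int\langle\alpha(x,h),\Xi(p,j)\rangle\,d\nu^f=\int_M\sum_i\langle\alpha(x,h_i(x)),\Xi_i(x)\rangle\,d\Ha ,
\]
where $\Xi_i:=\int_{\{h=h_i\}}\Xi\,d\nu_x$. Since $\Xi$ is odd in $p$ and affine in $j$,
\begin{equation}\label{eq:Xi}
\Xi_i=S_i\,\Xi(n_M,g_i/S_i)\qquad\text{on }\{S_i\neq0\}.
\end{equation}
In particular, $\Xi_i\neq0$ on this set. So a subset of $\{S_i\neq0\}$ is $\Ha$-null whenever the graph of $h_i$ over it is null for the mass measure of $G$.

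By (G3), the current $G$ is integer rectifiable. Its mass measure is therefore carried by countably many $C^1$ submanifolds of $\Omega\times\R$ of dimension $d-1$. At almost every point, the tangent plane of such a submanifold is spanned by the orientation of $G$. For a.e.\ $x$ with $S_i(x)\neq0$, the point $(x,h_i(x))$ thus lies on one of these submanifolds, and by~\eqref{eq:Xi} the tangent plane there is
\[
\{v+(v\cdot g_i/S_i)\,e_*\;:\;v\perp n_M(x)\}.
\]
This plane does not contain $e_*$. Near that point the submanifold is consequently the graph of a $C^1$ function $f$ over a $C^1$ hypersurface of $\Omega$, and we may extend $f$ to $C^1(\Omega)$. At the point $x$ we have $h_i=f$ and $\Pi_{n_M}\nabla f=g_i/S_i$. Countably many such graphs suffice.

Finally, on each of these graphs the area element is $(1+|g_i/S_i|^2)^{1/2}\,d\Ha(x)$, while $|\Xi_i|=|S_i|(1+|g_i/S_i|^2)^{1/2}$. So $|S_i|$ is the multiplicity of $G$, which is an integer.
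\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:plane}]
We parametrize each component $\gamma$ of $\p A_l$ by arc length. We denote its length by $\ell_\gamma$, its unit tangent by $\ta$, its normal by $n$ and its curvature by $w$. Then $\ta'=wn$ and $j_l=w'\ta$. Let $D_\gamma:=\int_\gamma|w'|^2$, and let $\bar w$ be the mean value of $w$ on $\gamma$. We have
\begin{equation}\label{eq:oscillation}
|w-\bar w|\leq(\ell_\gamma D_\gamma)^{\frac12}\qquad\text{and}\qquad|\bar w|\leq2\pi/\ell_\gamma .
\end{equation}
The second bound holds because the total curvature of an embedded closed curve in a flat torus is $0$ or $\pm2\pi$.

\textit{Step 1: Short curves.}
Let $\epsilon<\min\{1,L\}$ and suppose that $\ell_\gamma\leq\epsilon$. Then $\gamma$ is contractible, so $\int_\gamma n=0$. Also $\int_\gamma wn=\int_\gamma\ta'=0$. Hence $\int_\gamma(w-\bar w)n=0$, and an integration by parts gives
\[
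\int_\gamma w'\ta=-\int_\gamma(w-\bar w)\,w\,n=-\int_\gamma(w-\bar w)^2\,n .
\]
For $X\in C^1(\Omega;\R^2)$, we compare $X$ with its value at a point of $\gamma$. Using~\eqref{eq:oscillation}, we obtain
\[
\Big|\int_\gamma n\cdot X\Big|+\Big|\int_\gamma j_l\cdot X\Big|
\leq C\|X\|_{C^1}\Big(\ell_\gamma^2+\ell_\gamma^2D_\gamma+\ell_\gamma^{3/2}D_\gamma^{1/2}\Big).
\]
The sum of the right-hand side over all components with $\ell_\gamma\leq\epsilon$ is at most $C\epsilon\|X\|_{C^1}$.

\textit{Step 2: Long curves.}
Order the components of $\p A_l$ by decreasing length, so that the $m$-th one has length at most $C/m$. Pass to a subsequence along which each of these lengths converges. If the $m$-th limit is positive, then by~\eqref{eq:oscillation} the constant-speed parametrizations of the $m$-th components are bounded in $H^3$. After a diagonal argument they converge, weakly in $H^3$ and strongly in $C^2$, to an immersed closed curve $\gamma_m$. We denote its tangent, normal and curvature by $\ta_m$, $n_m$ and $w_m$. The total length of the $\gamma_m$ is finite, and $\sum_m\int_{\gamma_m}|w_m'|^2\leq D$. Combining this with Step~1 and letting $\epsilon\to0$, we find for all $X\in C^1(\Omega;\R^2)$ that
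\begin{equation}\label{eq:curves}
\int X\cdot n_A\,d\omega_A=\sum_m\int_{\gamma_m}X\cdot n_m,\qquad
\int X\cdot d\bar J=\sum_m\int_{\gamma_m}w_m'\,X\cdot\ta_m .
\end{equation}
The first identity shows that the curves $\gamma_m$ cover $\p^*A$ up to a null set.

\textit{Step 3: Cancellation.}
Split the curves $\gamma_m$ into countably many embedded arcs. Almost every point of their union lies on finitely many arcs. At almost every point where two arcs meet, they are tangent, so near that point they are $H^3$ graphs over the same line. The first three derivatives of two $H^3$ functions agree almost everywhere on the set where the functions agree.

Consequently, at almost every point of the union, two arcs with the same normal have the same curvature $w_m$ and the same flux $w_m'\ta_m$. Two arcs with opposite normals have opposite curvatures and opposite fluxes. By the first identity in~\eqref{eq:curves}, the normals of the arcs through a point add up to $n_A$ almost everywhere on $\p^*A$, and to zero almost everywhere else. The fluxes therefore add up to zero outside $\p^*A$. On $\p^*A$ they add up to the flux of a single arc with normal $n_A$. This flux equals $\nS H_A$, since an $H^1$ function of one variable agrees with a $C^1$ function outside a set of arbitrarily small measure. The second identity in~\eqref{eq:curves} now gives $\bar J=\nS H_A\,\omega_A$.
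\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compactness}]
By Lemma~\ref{lem:invisible}, we have $\sum_iS_i=1$ almost everywhere on $\p^*A$. So at almost every point of $\p^*A$ there is an index $i$ with $S_i\neq0$, and $H_A=(S_i/N_i)h_i$ by~\eqref{eq:atoms}. Using Lemma~\ref{lem:graph}, we partition almost all of $\p^*A$ into countably many Borel sets on each of which $i$, $S_i$ and $N_i$ are constant and $h_i$ agrees with a $C^1$ function. This shows that $A$ has differentiable curvature, with
\begin{equation}\label{eq:gradient}
\nS H_A=\frac{g_i}{N_i},\qquad
|\nS H_A|^2\leq\frac1{N_i}\int_{\{h=h_i\}}|j|^2\,d\nu_x\leq\int|j|^2\,d\nu_x .
\end{equation}
Integration over $\p^*A$ gives $\int|\nS H_A|^2\,d\omega_A\leq D$. For $d=2$, the remaining assertions are contained in Lemma~\ref{lem:plane}.

For $d\geq3$, let $\Sigma_1$ be the set of those $x\in\p^*A$ for which $\nu_x$ has total mass one. At almost every such point there is a single atom, with $N_1=S_1=1$. Hence $p=n_A$ holds $\nu_x$-a.e., and $\nS H_A=\int j\,d\nu_x$ by~\eqref{eq:gradient}. With $\nu':=\nu-\nu^f\llcorner\{x\in\Sigma_1\}$, we therefore have
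\[
\int X\cdot d\bar J-\int X\cdot\nS H_A\,d\omega_A=\int X\cdot j\,d\nu'-\int_{\p^*A\setminus\Sigma_1}X\cdot\nS H_A\,d\omega_A .
\]
On $\p^*A\setminus\Sigma_1$ the mass of $\nu_x$ is at least $2$. So the projection of $\nu'$ to $\Omega$ is at most $2(\bar\omega-\omega_A)$, and $\omega_A\llcorner(\p^*A\setminus\Sigma_1)\leq\bar\omega-\omega_A$. The Cauchy--Schwarz inequality now gives~\eqref{eq:defect}, because $\sqrt2+1\leq3$.
\end{proof}

\end{document}
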